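\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\LL}{\mathcal L}

\title{Endpoint Estimates for Bourgain's Polynomial Maximal Function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Ergodic averages along an integer polynomial converge almost everywhere for functions in $L^s$, $s>1$, and may diverge for functions in $L^1$. We prove that they converge for every $f\in L\log L\log\log L$, and that their maximal function is then integrable. On the integers the maximal function obeys the corresponding modular estimate, and its $\ell^s$ norm is $O(s'\log s')$ as $s\to1$. The integrability statement and the norm bound are optimal up to the factors $\log\log L$ and $\log s'$.
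\end{abstract}

\maketitle

\section{Introduction}

Let $P$ be a polynomial of degree $k\ge2$ with integer coefficients. The maximal function
\[
M_Pf(x)=\sup_{N\ge1}\frac1N\sum_{n=1}^N|f(x-P(n))|,\qquad x\in\Z,
\]
is the basic discrete operator with a polynomial phase: its multipliers are Weyl sums. Bourgain \cite{B} proved that it is bounded on $\ell^s(\Z)$ for $s>1$. He also proved that, in every invertible probability preserving system $(X,\mu,T)$, the averages
\[
A_Nf=\frac1N\sum_{n=1}^Nf\circ T^{P(n)}
\]
converge almost everywhere for $f\in L^s(X)$. The $\ell^s$ theory was developed further by Ionescu and Wainger \cite{IW}; see \cite{KMSZ} for a recent account. At $s=1$ convergence fails, as Buczolich and Mauldin \cite{BM} showed for the squares and LaVictoire \cite{LV} for higher powers.

This paper concerns the gap between these results. In the continuous setting such gaps have been narrowed by Orlicz estimates. Seeger, Tao and Wright \cite{STW} treated singular Radon transforms, and Fragkos, Krause and Lacey \cite{FKL} recently showed that Stein's purely quadratic Carleson operator is not of weak type $(1,1)$ but satisfies an $L\log L$ modular estimate. On the arithmetic side, endpoint results are available for the primes. Trojan \cite{Tr} obtained convergence in $L(\log L)^2\log\log L$; see also Lacey, Mousavi and Rahimi \cite{LMR}. There the complete exponential sums of denominator $q$ decay almost like $q^{-1}$. For polynomials they decay no faster than $q^{-1/2}$, and to our knowledge convergence was not known in any class $L(\log L)^C$, even for $P(n)=n^2$.

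Following \cite{FKL}, put $\log_1t=\log(10+t)$ and $\log_2t=\log_1\log_1t$. Let
\[
\LL(t)=\log_1t\,\log_2t,\qquad \Phi(t)=t\,\LL(t).
\]

\begin{theorem}\label{t:ergodic}
If $\int_X\Phi(|f|)\,d\mu<\infty$, then $A_Nf$ converges almost everywhere, and
\begin{equation}\label{e:L1}
\int_X\sup_N|A_Nf|\,d\mu\lesssim 1+\int_X\Phi(|f|)\,d\mu .
\end{equation}
\end{theorem}

Behind this are the following estimates on the integers. Here $s'=s/(s-1)$.

\begin{theorem}\label{t:discrete}
For every $\alpha>0$,
\[
|\{M_Pf>\alpha\}|\lesssim\sum_{x\in\Z}\frac{|f(x)|}{\alpha}\log_1\Big(\frac{|f(x)|}{\alpha}\Big)\log_2\Big(\frac{|f(x)|}{\alpha}\Big).
\]
Moreover, for $1<s\le2$,
\[
s'\lesssim\|M_P\|_{\ell^s\to\ell^s}\lesssim s'\log_1s' .
\]
\end{theorem}

Inequality \eqref{e:L1} is false for every Young function that is $o(t\log t)$; see Proposition~\ref{p:lower}. So only the double logarithm in it is in question. We do not decide whether that factor is needed, nor do we find the exact class for almost everywhere convergence, which may be larger than $L\log L$. The endpoint problem of \cite{FKL} for the quadratic Carleson operator itself is not settled here.

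\subsection{Strategy and techniques}
Take $f=\one_F$, where $F$ has density $e^{-R}$. As in \cite{FKL}, we split the operator into a high part, small in $\ell^2$, and a low part that has to be estimated near $\ell^1$. The low part consists of the major arcs with denominator at most $e^{CR}$. In Bourgain's argument it is compared with a positive kernel by passing to a common denominator. That denominator is doubly exponential in $R$, so about $e^{CR}$ scales lie below it. Bounding each of them in $\ell^1$ loses a power of the density.

We let the modulus depend on the function. At one fixed small scale we cut $F$ into pieces. Each piece lies in a residue class to a modulus $m\le e^{CR\log R}$ and has no substantial density increment on smaller classes. The denominators dividing $m$ give a positive kernel. The other denominators are controlled by a level inequality: their weighted $\ell^2$ energy is bounded in terms of the \emph{square} of the density of the piece, as if the piece were a constant function on its class. This bound passes to all larger scales by averaging. Only $O(R\log R)$ scales remain.

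The level inequality rests on hypercontractivity for global functions, due to Keevash, Lifshitz, Long and Minzer \cite{KLLM} and sharpened by Keller, Lifshitz and Marcus \cite{KLM}. The idea of applying it to rational frequencies, against a density increment alternative, is that of Green and Sawhney \cite{GS} in their work on the Furstenberg--S\'ark\"ozy theorem. We need a version that allows prime powers and is valid on intervals of length $e^{CR\log R}$, so we give a complete proof. To reach such short intervals we adapt the order of the moment to the size of the denominators.

\section{Notation}

\subsection{General conventions}
Implicit constants, and the constants $C,C_i,\varepsilon>0$, depend only on $P$. The value of $\varepsilon$ may decrease from line to line. We write $e(t)=e^{2\pi it}$, and $p$ always denotes a prime. The denominator of $\theta\in\Q/\Z$ is $q(\theta)$, and $\widehat\nu(\theta)=\sum_y\nu(y)e(-\theta y)$. We write $d\mid m^\infty$ if $d$ divides a power of $m$.

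We use the large sieve \cite[Chapter~7]{IK} and its dual in the following form. Suppose $(a_\theta)$ is supported on denominators that are at most $U$ and coprime to $u$. If $\mathcal P$ is a progression of step $u$ with at most $Y$ terms, where $Y\ge U^2$, then
\begin{equation}\label{e:sieve}
\sum_{x\in\mathcal P}\Big|\sum_\theta a_\theta e(\theta x)\Big|^2\lesssim Y\sum_\theta|a_\theta|^2 .
\end{equation}

\subsection{Smooth averages}
From now on $N$ ranges over powers of $2$. Fix a smooth $\psi\ge\one_{[1,2]}$ supported in $[1/2,4]$, and set
\[
\sigma_N=\sum_nN^{-1}\psi(n/N)\,\delta_{P(n)} .
\]
Then $\|\sigma_N\|_1\lesssim1$ and $M_Pf\lesssim\sup_N\sigma_N*|f|$. For $N$ larger than a constant $N_P$, the image of $N^{-1}\psi(t/N)\,dt$ under $P$ has a smooth density $K_N$. It is supported where $|x|\simeq N^k$, and
\begin{equation}\label{e:K}
|K_N^{(j)}|\lesssim_jN^{-k(j+1)},\qquad \int K_N=\int\psi .
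\end{equation}

\subsection{Complete sums}
For $\theta$ of denominator $q$, let $G(\theta)=q^{-1}\sum_{n\bmod q}e(-\theta P(n))$. Then $G(\theta_1+\theta_2)=G(\theta_1)G(\theta_2)$ when the denominators are coprime. With $\delta=1/(2k)$, Hua's estimate \cite[Chapter~7]{V} gives
\begin{equation}\label{e:Hua}
|G(\theta)|\lesssim q(\theta)^{-\delta}.
\end{equation}
For all large $p$ and all $j\ge1$ we also have
\begin{equation}\label{e:Weil}
|G(\theta)|^2\lesssim p^{-1-(j-1)\delta}\qquad\text{if }q(\theta)=p^j .
\end{equation}
For $j=1$ this is Weil's bound \cite[Chapter~11]{IK}. For $j\ge2$ only the $n$ with $p\mid P'(n)$ contribute, so $|G(\theta)|\le k/p$, and we multiply this by \eqref{e:Hua}.

\subsection{Major arc operators}
For finitely supported $c\colon\Q/\Z\to\mathbb C$, define
\[
T_N^cf(x)=\sum_{y\in\Z}K_N(x-y)\sum_\theta c(\theta)e(\theta(x-y))f(y).
\]
Let $G_U=G\,\one_{q(\theta)\le U}$. The circle method gives
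\begin{equation}\label{e:circle}
\|\sigma_N*f-T_N^{G_U}f\|_2\lesssim N^{-\varepsilon}\|f\|_2,\qquad \tfrac12N^{1/10}\le U\le N^{1/10}.
\end{equation}
Indeed, within $N^{1/10-k}$ of a fraction $\theta$ with $q(\theta)\le U$, both multipliers equal $G(\theta)\widehat K_N(\xi-\theta)+O(N^{-1/2})$. Elsewhere the first is $O(N^{-\varepsilon})$ by Weyl's inequality \cite[Chapter~2]{V}, and the second is $O(N^{-1})$ by \eqref{e:K}.

\section{One logarithm is necessary}

The lower bounds come from point masses.

\begin{proposition}\label{p:lower}
We have $\|M_P\|_{\ell^s\to\ell^s}\gtrsim s'$ for $1<s\le2$. If a Young function $\Psi$ satisfies $\Psi(t)=o(t\log t)$, then \eqref{e:L1} cannot hold for all systems with $\Psi$ in place of $\Phi$.
\end{proposition}

\begin{proof}
Since $M_P\one_{\{0\}}(P(n))\ge1/n$ and $P$ takes each value at most $k$ times,
\[
\|M_P\one_{\{0\}}\|_s\ge\Big(k^{-1}\sum_nn^{-s}\Big)^{1/s}\gtrsim s'.
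\]
Next take the shift on $\Z/q\Z$ and $f=q\one_{\{0\}}$. The values $P(n)$ with $C\le n\le C^{-1}q^{1/k}$ are distinct modulo $q$. Hence the left side of \eqref{e:L1} is $\gtrsim\log q$, while $\int\Psi(f)=\Psi(q)/q=o(\log q)$.
\end{proof}

\section{Positive results}

\subsection{A multi-frequency inequality}
We first bound a maximal function of the operators $T_N^c$ in terms of local Fourier coefficients. The method is Bourgain's \cite{B}: a Rademacher--Menshov argument below the common denominator, and periodicity above it. We need to keep track of the dependence on $s$.

\begin{lemma}\label{l:multi}
Let $1<s\le2$, and let $u,U,D,L$ be positive integers with $L\ge uU^2$ and $(u,D)=1$. Suppose $c$ is supported on the $\theta$ with $q(\theta)\le U$ and $q(\theta)\mid D$. For $t$ in a block $B=[jL,(j+1)L)$, $j\in\Z$, put
\[
v_\theta(t)=\frac{c(\theta)}L\sum_{y\in B\cap\Z}f(y)e(-\theta y).
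\]
If $N_0\ge\max(L,N_P)$, then for every $b\in\Z$,
\[
\Big\|\sup_{N\ge N_0}|T_N^cf|\Big\|_{\ell^s(b+u\Z)}
\lesssim u^{-1/s}s'\log_1\Big(\frac{\log D}{s'}\Big)\|v\|_{L^s(\R;\ell^2)}+\frac{L\|c\|_1}{N_0}\|f\|_s .
\]
\end{lemma}

\begin{proof}
Set $V_N(t,x)=\sum_\theta e(\theta x)(K_N*v_\theta)(t)$. If $L\le H\le N$ and $|t-x|\le H$, then \eqref{e:K} gives
\[
|T_N^cf(x)-V_N(t,x)|\lesssim\|c\|_1HN^{-2k}\sum_{|y-x|\lesssim N^k}|f(y)| .
\]
We use $H=L$ for $N_0\le N<DN_0$, and $H=DL$ for $N\ge DN_0$. Summed over $N$, these errors give the last term of the lemma. Now average over $t$. It remains to bound, in each of the two ranges, $\sup_N|V_N|$ in the norm
\[
\|V\|_H=\Big(\int_\R\frac uH\sum_{x\equiv b\ (u),\ |x-t|\le H}|V(t,x)|^s\,dt\Big)^{1/s}
\]
by $s'\log_1(\log D/s')\|v\|_{L^s(\ell^2)}$.

In the second range, $V_N$ is $D$-periodic in $x$, and the normalized sum over $x$ is dominated by a constant times the average over $x\bmod D$. For fixed $x$, the supremum is dominated by the Hardy--Littlewood maximal function of $\sum_\theta e(\theta x)v_\theta$. The maximal theorem, H\"older's inequality and Parseval's identity give the bound $s'\|v\|_{L^s(\ell^2)}$.

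In the first range, H\"older's inequality and \eqref{e:sieve} show that for any functions $a^i\colon\R\to\ell^2$ supported on the same frequencies as $c$,
\begin{equation}\label{e:freeze}
\Big\|\sup_i\Big|\sum_\theta e(\theta x)a^i_\theta(t)\Big|\Big\|_H\lesssim\Big\|\Big(\sum_i\|a^i\|_{\ell^2}^2\Big)^{1/2}\Big\|_{L^s}.
\end{equation}
In particular, each $V_N$ has norm $O(\|v\|_{L^s(\ell^2)})$. For any scales $N_0\le N_1<N_2<\cdots$ we have
\begin{equation}\label{e:square}
\Big\|\Big(\sum_i\|(K_{N_i}-K_{N_{i+1}})*v\|_{\ell^2}^2\Big)^{1/2}\Big\|_{L^s}\lesssim s'\|v\|_{L^s(\ell^2)} .
\end{equation}
This is Hilbert-valued Calder\'on--Zygmund theory, since \eqref{e:K} gives $\sum_N|\widehat K_N-\widehat K_{2N}|\lesssim1$ and $\sum_N|K_N'(x)|\lesssim|x|^{-2}$.

The first range contains $O(1+\log D)$ scales. Split them into at most $s'$ consecutive groups of at most $2^l$ scales each, with $l\lesssim\log_1(\log D/s')$. The first scales of the groups contribute $O(s')\|v\|_{L^s(\ell^2)}$ in total. Within a group, the difference between $V_N$ and the first term is a sum of at most one increment from each of the $l$ dyadic subdivisions of the group. By \eqref{e:freeze} and \eqref{e:square}, each level of subdivision, taken over all groups at once, contributes $O(s')\|v\|_{L^s(\ell^2)}$.
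\end{proof}

The case $s=2$ disposes of the high part.

\begin{corollary}\label{c:high}
If $U$ is a large integer and $c$ is supported on denominators at most $U$, then
\[
\Big\|\sup_{N\ge U^{10}}|\sigma_N*f-T_N^cf|\Big\|_2\lesssim\big(\|c-G\|_\infty\log U+U^{-\varepsilon}\big)\|f\|_2 .
\]
\end{corollary}

\begin{proof}
Apply Lemma~\ref{l:multi} with $s=2$, $u=1$, $L=U^2$ and $D=\operatorname{lcm}(1,\dots,U)\le e^{2U}$. The dual of \eqref{e:sieve} bounds $\|v\|_2$. For any $a$ supported on denominators at most $U$, we obtain
\begin{equation}\label{e:l2multi}
\Big\|\sup_{N\ge U^{10}}|T_N^af|\Big\|_2\lesssim\|a\|_\infty\log U\,\|f\|_2 .
\end{equation}
By \eqref{e:circle} we may replace $\sigma_N*f$ by $T_N^{a_N}f$, where $a_N=G_{2^jU}$ and $j$ is the largest integer with $(2^jU)^{10}\le N$. Write
\[
a_N-c=(G_U-c)+\sum_{1\le i\le j}(G_{2^iU}-G_{2^{i-1}U}).
\]
Apply \eqref{e:l2multi} to the first term. Apply it with $2^iU$ in place of $U$ to the $i$-th term, and sum using \eqref{e:Hua}.
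\end{proof}

\subsection{The level inequality}
A function $g$ on a finite product of finite probability spaces has a Hoeffding decomposition $g=\sum_Ig_I$. Here $g_I$ depends only on the coordinates in $I$ and has mean zero in each of them. The next lemma is a variant of the hypercontractive inequalities of \cite{KLLM,KLM}.

\begin{lemma}\label{l:moment}
If $g$ takes values in a real Hilbert space $\mathcal H$ and $r\ge2$, then
\[
\E\|g\|^r\le\sum_S(3r)^{r|S|}\,\E_{x_S}\Big(\sum_{I\supseteq S}(4r)^{|I\setminus S|}\,\E_{x_{I\setminus S}}\|g_I\|^2\Big)^{r/2}.
\]
\end{lemma}

\begin{proof}
For $a,h\in\mathcal H$,
\[
\|a+h\|^r\le\|a\|^r+r\|a\|^{r-2}\langle a,h\rangle+2r^2\|a\|^{r-2}\|h\|^2+(3r)^r\|h\|^r .
\]
This follows from Taylor's formula when $\|h\|\le\|a\|/r$, and from the triangle inequality otherwise. So if $h$ is random with mean zero,
\[
\E\|a+h\|^r\le\big(\|a\|^2+4r\,\E\|h\|^2\big)^{r/2}+(3r)^r\,\E\|h\|^r .
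\]
We induct on the number of coordinates. Apply the last inequality in $x_1\in\Omega_1$, with $a=\E_{x_1}g$ and $h=g-a$. The first term is the $r$-th power of the norm of $(a,\sqrt{4r}\,h)$, a function of the other coordinates with values in $\mathcal H\oplus L^2(\Omega_1;\mathcal H)$. The inductive hypothesis for this function gives the terms with $1\notin S$. The hypothesis for $h(x_1,\cdot)$, with $x_1$ fixed, gives the terms with $1\in S$.
\end{proof}

For the rest of the paper $R$ is larger than a suitable constant, and
\[
z=R\log R,\qquad\beta=1/\log z .
\]
Let $\varpi(\theta)$ be the largest prime power dividing $q(\theta)$, with the convention $\varpi(0)=z$.

\begin{proposition}\label{p:level}
Let $Q\ge e^z$ and $Y\ge Q^{30}$, and let $u$ be divisible by every prime $p\le z$. Suppose $0\le\nu\le e^R/Y$ is supported on a progression of step $u$ with at most $2Y$ terms, and that
\begin{equation}\label{e:spread}
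q\sum_{y\equiv a\ (q)}\nu(y)\le q^\beta\qquad\text{for all $a$ and all $q\le Q$ coprime to $u$.}
\end{equation}
Then
\[
\sum_{q(\theta)\le Q,\ (q(\theta),u)=1}\Big(\frac{\varpi(\theta)}z\Big)^{\delta/4}|G(\theta)\widehat\nu(\theta)|^2\lesssim1 .
\]
\end{proposition}

\begin{proof}
All moduli in this proof are coprime to $u$, so their prime factors exceed $z$. Define a multiplicative weight by
\[
\gamma(p^j)=C_0\,p^{-1-(j-1)\delta}(p^j/z)^{\delta/2}.
\]
Note that $p^{j\beta}=e\cdot(p^j/z)^\beta$ and $\beta\le\delta/4$. If $C_0$ is large, \eqref{e:Weil} gives
\[
(\varpi(\theta)/z)^{\delta/4}|G(\theta)|^2\le\gamma(q)q^{-\beta},\qquad q=q(\theta).
\]
We also have
\begin{equation}\label{e:gamma}
\gamma(p^j)\le\frac{C_0}z,\qquad\eta_p:=2\sum_{j\ge1}\gamma(p^j)p^{j\beta}\lesssim\frac1z\Big(\frac zp\Big)^{3/4}.
\end{equation}
Write $\Pi_q\nu(x)=\sum_{q(\theta)=q}\widehat\nu(\theta)e(\theta x)$. This function is real, and we take its norms with respect to the mean over a period. The term $q=1$ is at most $1$ by \eqref{e:spread}. It is therefore enough to prove
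\begin{equation}\label{e:levels}
\sum_{q\le V}\gamma(q)\|\Pi_q\nu\|_2^2\lesssim\exp(2^i/4),\qquad V=\min(z^{2^i},Q),
\end{equation}
for each $i\ge1$ with $z^{2^{i-1}}<Q$. Indeed, $q^{-\beta}\le\exp(-2^i/2)$ when $q>z^{2^{i-1}}$, so we can then sum over $i$.

Fix $i$, and let $r$ be the least even integer with $r\ge8R\,2^{-i}$. Then $2\le r\le8R$, and
\begin{equation}\label{e:length}
V^{r+1}\le z^{8R}Q^3\le Y .
\end{equation}
For $q_0\le V$ set $\nu_{q_0,a}=q_0^{1-\beta}\,\nu\,\one_{a+q_0\Z}$. This has total mass at most $1$ by \eqref{e:spread}. Define
\[
Z=\max_{q_0\le V,\ a}\ \sum_{q\le V/q_0,\ (q,q_0)=1}\gamma(q)\|\Pi_q\nu_{q_0,a}\|_2^2 .
\]
We show that $Z\lesssim e^{2R/r}$, which implies \eqref{e:levels}.

Choose $q_0,a$ attaining the maximum. Put $\lambda=\nu_{q_0,a}$ and $g=\sum_q\gamma(q)\Pi_q\lambda$, with the same range of $q$. Then $Z=\sum_yg(y)\lambda(y)$. The frequencies of $g^{r/2}$ have denominators at most $V^{r/2}$ and coprime to $uq_0$. By H\"older's inequality, \eqref{e:sieve} and \eqref{e:length},
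\begin{equation}\label{e:holder}
Z^r\le\sum_y|g(y)|^r\lambda(y)\lesssim e^R\,\E|g|^r .
\end{equation}

Regard $g$ as a function on a product of groups $\Z/p^{J}\Z$, one for each relevant prime, with $J$ large. Its Hoeffding component $g_I$ is the sum of the terms for which $I$ is the set of primes dividing $q$. Fix a set $S$ of primes and the coordinates $x_S$. For $I\supseteq S$ write $q=q_1q_2$, where the primes dividing $q_1$ are exactly those of $S$, and $(q_1,q_2)=1$. The formula for Ramanujan sums gives
\[
\Pi_{q_1q_2}\lambda(x)=\sum_{d}\pm\,\Pi_{q_2}\big(d\,\lambda\one_{x+d\Z}\big)(x),
\]
where $d$ runs over the $2^{|S|}$ divisors of $q_1$ with $q_1/d$ squarefree. Each function in parentheses equals $d^\beta\nu_{q_0d,a'}$, with $a'$ determined by $a$ and $x_S$. Moreover $q_2\le V/(q_0d)$ and $(q_2,q_0d)=1$.

Since $r\le8R$ and $z=R\log R$, \eqref{e:gamma} gives $4r\gamma(p^j)\le1$. We use the triangle inequality in $q_1$ and $d$, orthogonality in $q_2$, and the definition of $Z$. The result is
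\[
\Big(\sum_{I\supseteq S}(4r)^{|I\setminus S|}\,\E_{x_{I\setminus S}}|g_I|^2\Big)^{1/2}\le Z^{1/2}\prod_{p\in S}\eta_p .
\]
Lemma~\ref{l:moment} now yields
\[
\E|g|^r\le Z^{r/2}\prod_{p>z}\big(1+(3r\eta_p)^r\big)\lesssim Z^{r/2},
\]
because \eqref{e:gamma} gives $\sum_{p>z}(3r\eta_p)^r\lesssim z(Cr/z)^r\lesssim r2^{-r}$. With \eqref{e:holder}, this proves $Z\lesssim e^{2R/r}$.
\end{proof}

\subsection{The primes dividing the modulus}
At these primes we use positivity instead. We express the distribution of $P$ as a rapidly convergent sum of periodic nonnegative measures.

\begin{lemma}\label{l:padic}
Suppose every prime dividing $m$ does so to a power at least $5k$. Then there are nonnegative functions $\pi_d$ on $\Z/md\Z$, indexed by $d\mid m^\infty$, such that
\[
\sum_dd^{\delta/2}\|\pi_d\|_1\lesssim1,\qquad
G(\theta)=\sum_{d\,:\,q(\theta)\mid md}\widehat\pi_d(\theta)\quad\text{whenever }q(\theta)\mid m^\infty .
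\]
\end{lemma}

\begin{proof}
Let $n\in\Z_p$, and let $w$ be the $p$-adic valuation of $P'(n)$. It is constant on $n+p^{w+1}\Z_p$. By Hensel's lemma, $P$ carries the uniform measure on this ball to the uniform measure on $P(n)+p^{2w+1}\Z_p$. Factoring $P'$ over an algebraic closure of $\Q_p$ shows that the valuation is at least $w$ with probability $O(p^{-w/k})$, uniformly in $p$.

If $p^{l}$ exactly divides $m$, set $d_p(n)=p^{\max(0,2w+1-l)}$. For $j\ge1$, the event $d_p=p^j$ has probability $O(p^{-(l+j-1)\delta})$. Since $l\ge5k$, it follows that $\E\,d_p^{\delta/2}\le1+Cp^{-2}$.

On $\Omega=\prod_{p\mid m}\Z_p$, restrict Haar measure to $\{\prod_pd_p=d\}$ and take its image under $P$. This image is invariant under $md\,\Omega$, so its Fourier coefficients vanish unless $q(\theta)\mid md$. Let $\pi_d$ be its projection to $\Z/md\Z$. The formula for $G$ follows by summing over $d$. The moment bound follows from $\prod_p(1+Cp^{-2})<\infty$.
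\end{proof}

\subsection{The $L\log_1L\log_2L$ estimate}
Both theorems are consequences of the following bound.

\begin{proposition}\label{p:restricted}
For all finite nonempty $E,F\subset\Z$,
\[
\sum_{x\in E}M_P\one_F(x)\lesssim|F|\,\LL\big(|E|/|F|\big).
\]
\end{proposition}

\begin{proof}
Let $R=C_1\log_1(|E|/|F|)$, with $C_1$ large. We must bound the sum by $O(z|F|)$. Put
\[
Q=\lceil e^{C_3z}\rceil,\qquad L=Q^{40k},\qquad N_0=L^2,
\]
where the large constant $C_3$ is chosen at the end. There are $O(z)$ scales $N<N_0$, and each contributes $O(|F|)$.\emph{Decomposition of $F$.} Let $W=\prod_{p\le z}p\le e^{2z}$ and $m(n)=(Wn)^{5k}$. For a subset $S$ of a block $B=[jL,(j+1)L)$, write
\[
\Delta(S;q,b)=\frac qL\,|S\cap(b+q\Z)| .
\]
This is at most $2$ when $q\le L$. If $q\mid q'$, it is an average of values $\Delta(S;q',b')$.

In each block start with $F'=F\cap B$. As long as $|F'|>e^{-R}L$, choose $n$ and $b$ to maximize $n^{-\beta}\Delta(F';m(n),b)$ subject to $m(n)\le L$. With $m=m(n)$, remove from $F'$ the piece $S=F'\cap(b+m\Z)$.

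The maximum is at least $e^{-R}$, as one sees by taking $n=1$. Hence $\rho=\Delta(S;m,b)$ lies in $[e^{-R},2]$, and $n^\beta\le2e^R$. Therefore
\begin{equation}\label{e:modulus}
m\le e^{C_2z},
\end{equation}
with $C_2$ independent of $C_3$, and we may assume $m\le Q$. If $w\le Q^2$, then $mw\mid m(nw)$ and $m(nw)\le L$. So maximality gives
\begin{equation}\label{e:piece}
\Delta(S;mw,b')\le\rho\,w^\beta\qquad\text{for all $w\le Q^2$ and all $b'$.}
\end{equation}

Let $F_{m,b}$ be the union, over all blocks, of the pieces with modulus $m$ and residue $b\bmod m$. Each block contains at most one such piece. Call its density $\rho_B$, and set $\rho_B=0$ if there is none. At most $e^{2C_2z}$ of the sets $F_{m,b}$ are nonempty. What remains of $F$ is a set $F_0$ of density at most $e^{-R}$ in every block.

\emph{The remainder.} Take $U=\lfloor e^{R/4}\rfloor$. For $N\ge N_0$ we have the pointwise bound $|T_N^{G_U}\one_{F_0}|\lesssim U^2e^{-R}$. By Corollary~\ref{c:high} and \eqref{e:Hua},
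\[
\sum_{x\in E}\sup_{N\ge N_0}\sigma_N*\one_{F_0}(x)\lesssim e^{-R/2}|E|+e^{-\varepsilon R}|F|^{1/2}|E|^{1/2}\lesssim|F|,
\]
provided $C_1$ is large.

\emph{One class of pieces.} Fix $(m,b)$ and let $f=\one_{F_{m,b}}$. Let $G'$ be the restriction of $G$ to denominators that are at most $Q$ and coprime to $m$. Every $\theta$ is uniquely a sum $\theta_1+\theta_2$ with $q(\theta_1)\mid m^\infty$ and $(q(\theta_2),m)=1$. Using Lemma~\ref{l:padic}, define
\[
c(\theta_1+\theta_2)=G'(\theta_2)\sum_{d\le Q\,:\,q(\theta_1)\mid md}\widehat\pi_d(\theta_1).
\]
Then $c$ is supported on denominators at most $Q^3$, and $\|c-G\|_\infty\lesssim Q^{-\delta/2}$. Corollary~\ref{c:high} gives
\begin{equation}\label{e:highpiece}
\Big\|\sup_{N\ge N_0}|\sigma_N*f-T_N^cf|\Big\|_2\lesssim Q^{-\varepsilon}|F_{m,b}|^{1/2}.
\end{equation}
Let $s$ be the exponent with $s'=z$. We claim that
\begin{equation}\label{e:lowpiece}
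\Big\|\sup_{N\ge N_0}|T_N^cf|\Big\|_s\lesssim z\,|F_{m,b}|^{1/s}.
\end{equation}

Write $u=md\le Q^2$ and $f_{d,b'}=f\one_{b'+u\Z}$. Fourier inversion on $\Z/u\Z$ gives
\begin{equation}\label{e:expand}
T_N^cf=\sum_{d\le Q}\ \sum_{h\bmod u}\pi_d(h)\sum_{\substack{b'\bmod u\\ b'\equiv b\ (m)}}\one_{b'+h+u\Z}\cdot u\,T_N^{G'}f_{d,b'} .
\end{equation}
Fix $d$ and $b'$. On a block with $\rho_B>0$, set
\[
\nu=\frac{u}{L\rho_Bd^\beta}\,f_{d,b'}\one_B .
\]
This function satisfies the hypotheses of Proposition~\ref{p:level} with $Y=L/u$. The pointwise bound holds because $\rho_B\ge e^{-R}$, and \eqref{e:spread} is \eqref{e:piece} with $w=dq$.

Split $G'=\sum_{j\ge0}G'_j$, where $G'_j$ is the part with $2^{j-1}z<\varpi(\theta)\le2^jz$. The denominators in $G'_j$ divide an integer $D_j$ that is coprime to $u$ and satisfies $\log D_j\le2^{j+1}z$. Let $v$ be the function that Lemma~\ref{l:multi} associates with $G'_j$ and $f_{d,b'}$. On the block $B$ we have $u\,v_\theta=\rho_Bd^\beta G'_j(\theta)\widehat\nu(\theta)$. Proposition~\ref{p:level} therefore gives
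\[
u\|v(t)\|_{\ell^2}\lesssim2^{-j\delta/8}d^\beta\rho_B,\qquad t\in B .
\]
Also $L\sum_B\rho_B^s\le2m|F_{m,b}|$, and $\log_1(\log D_j/s')\lesssim1+j$. Apply Lemma~\ref{l:multi} with $U=Q$ and sum over the $O(\log Q)$ values of $j$. This yields
\[
\Big\|\sup_{N\ge N_0}|u\,T_N^{G'}f_{d,b'}|\Big\|_{\ell^s(b'+h+u\Z)}
\lesssim\Big(z\,d^{\beta-1/s}+\frac{Q^5}{L}\Big)|F_{m,b}|^{1/s}.
\]
The second term is smaller than the first. There are $d$ values of $b'$ in \eqref{e:expand}, so the left side of \eqref{e:lowpiece} is at most a constant times
\[
z\,|F_{m,b}|^{1/s}\sum_dd^{\beta+1/z}\|\pi_d\|_1 .
\]
Since $\beta+1/z\le\delta/2$, Lemma~\ref{l:padic} completes the proof of \eqref{e:lowpiece}.

\emph{Summation.} Combine \eqref{e:highpiece} and \eqref{e:lowpiece} with H\"older's inequality, first over $E$ and then over the at most $e^{2C_2z}$ pairs $(m,b)$. We obtain
\[
\sum_{m,b}\sum_{x\in E}\sup_{N\ge N_0}\sigma_N*\one_{F_{m,b}}(x)
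\lesssim Q^{-\varepsilon}e^{C_2z}|F|^{1/2}|E|^{1/2}+z\,e^{2C_2}|F|^{1/s}|E|^{1/z}.
\]
Since $|E|\le e^R|F|$ and $R\le z$, the second term is $O(z|F|)$. The first is $O(|F|)$ once $C_3$ is large.
\end{proof}

\subsection{Proofs of the theorems}

\begin{proof}[Proof of Theorem~\ref{t:discrete}]
We may assume that $f$ is finitely supported and $\alpha=1$. Let $F_j=\{2^{j-1}<|f|\le2^j\}$ for $j\ge0$, and let $E$ be a finite nonempty subset of $\{M_Pf>1\}$. Since $|f|\le\frac12+\sum_j2^j\one_{F_j}$, Proposition~\ref{p:restricted} gives
\[
|E|\le C\sum_{j\ge0}2^j|F_j|\,\LL\big(|E|/|F_j|\big).
\]
Fix a small constant $\tau>0$. As $\LL(t)\lesssim t^{1/4}$ for $t\ge1$, the terms with $|F_j|\le\tau4^{-j}|E|$ add up to at most $|E|/2$. In the other terms $\LL(|E|/|F_j|)\lesssim\LL(2^j)$. Hence $|E|\lesssim\sum_x\Phi(|f(x)|)$, which is the modular estimate.

For the norm bound, let $\varphi(t)=\log_2(t)/(1+t)$. This function is decreasing, and $\int_0^t\varphi\gtrsim\min(t,\LL(t))$. Proposition~\ref{p:restricted} and the bound $M_P\one_F\le1$ give
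\[
\sum_{x\in E}M_P\one_F(x)\lesssim\int_0^{|E|}\varphi(t/|F|)\,dt .
\]
Integrate this over the level sets $F=\{|f|>\lambda\}$. Writing $f^*$ for the decreasing rearrangement, we get
\[
\sum_{x\in E}M_Pf(x)\lesssim\int_0^{|E|}g(t)\,dt,\qquad g(t)=\int_0^\infty f^*(t/w)\,|\varphi'(w)|\,dw .
\]
The function $g$ is decreasing. By the Hardy--Littlewood--P\'olya majorization principle and Minkowski's inequality,
\[
\|M_Pf\|_s\lesssim\|g\|_s\lesssim\|f\|_s\int_0^\infty\frac{w^{1/s}\log_2w}{(1+w)^2}\,dw\lesssim s'\log_1s'\,\|f\|_s .
\]
The lower bound is Proposition~\ref{p:lower}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:ergodic}]
Let $A^*f=\sup_N|A_Nf|$, the supremum now being over all positive integers $N$. By Theorem~\ref{t:discrete} and Calder\'on's transference principle \cite{C}, $A^*$ has norm $O(s'\log_1s')$ on $L^s(X)$. We extrapolate as in Yano's theorem. Define $F_j\subset X$ as above, and use the exponent with $s'=j+2$ on $\one_{F_j}$:
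\[
\|A^*f\|_1\lesssim1+\sum_{j\ge0}2^j\LL(2^j)\,\mu(F_j)^{1-1/(j+2)}
\lesssim1+\sum_{j\ge0}2^j\LL(2^j)\big(\mu(F_j)+4^{-j}\big).
\]
This proves \eqref{e:L1}.

Now let $f_n=f\one_{\{|f|\le n\}}$, and apply \eqref{e:L1} to $(f-f_n)/\alpha$. Since $\Phi$ is doubling, dominated convergence gives $\limsup_n\|A^*(f-f_n)\|_1\lesssim\alpha$ for every $\alpha>0$. The averages $A_Nf_n$ converge almost everywhere by Bourgain's theorem \cite{B}. Hence so do the averages $A_Nf$.
\end{proof}

\end{document}
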